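\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
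\DeclareMathOperator{\ini}{in}

\title{Isomorphisms and spectra of quantized function algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all algebra isomorphisms between the quantized function algebras $R_q[G]$ of connected complex semisimple groups, where $q$ is not a root of unity. Each of them is composed of a torus automorphism, a transposition and a Hopf algebra isomorphism. This gives the automorphism group of $R_q[G]$ and solves the isomorphism problem for these algebras. The proof embeds $R_q[G]$ into a quantum torus by a Feigin homomorphism and applies a rigidity theorem for subalgebras of quantum tori.

Combining the same homomorphisms with the dual canonical basis, we also prove that, for simply connected $G$, the prime spectrum of $R_q[G]$ is homeomorphic to the Poisson prime spectrum of $\CC[G]$, as conjectured by Goodearl.
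\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has two goals:

$\bullet$ Find all automorphisms of the quantized function algebra $R_q[G]$ of a semisimple group $G$.

$\bullet$ Identify the Zariski topology on its prime spectrum.

\medskip

Our tool for both is the Feigin homomorphism from the upper half $U_q^+$ of a quantum group to a $q$-polynomial algebra (\cite{B,Jo2}). Berenstein and Rupel \cite{BR} extended it to Hall algebras by means of the following principle: a product of grouplike elements, weighted by suitably $q$-commuting variables, is again grouplike, so evaluation at it is a homomorphism from the dual algebra to a quantum torus. We apply this principle to a product running through both halves of the quantum group.

The automorphisms of $U_q^+$ and of square quantum matrices were the subject of conjectures of Andruskiewitsch--Dumas \cite{AD} and of Launois--Lenagan. Yakimov proved both in \cite{Y1,Y2}, and related results on other quantum nilpotent algebras were obtained in \cite{GY,JM}. The corresponding problem for $R_q[G]$ is pointed out in the introduction of \cite{Y1}. As far as we know, it had been solved only for $G=SL_2$, by Alev and Chamarie \cite{AC}. Our main result gives the answer for all $G$. Throughout, $q\in\CC^\times$ is not a root of unity.

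\begin{theorem}[Corollary \ref{cor:aut}]\label{th:aut intro}
Let $G$ be a connected complex semisimple group with maximal torus $T$, center $Z(G)$ and $c$ simple factors. Then
$$\Aut R_q[G]\cong \big((T\times T)/Z(G)\big)\rtimes\big((\ZZ/2)^c\rtimes \Out(G)\big)\ .$$
\end{theorem}

More generally, we list all isomorphisms $R_q[G]\to R_{q'}[G']$ (Theorem \ref{th:main}). In particular, two such algebras are isomorphic only if they are isomorphic as Hopf algebras (Corollary \ref{cor:iso}).

The results of \cite{Y1,Y2} rest on a connected grading and on a rigidity theorem for algebras lying between a quantum affine space and its quantum torus. The natural grading of $R_q[G]$ is not connected, and a Feigin image does not contain the generators of the ambient torus. We replace the grading by the filtration which the characters of $R_q[G]$ define. We then prove a rigidity theorem which only requires the algebra and the torus to have the same skew field of fractions (Theorem \ref{th:rigidity}). Its reduction to one variable is modeled on the proof of Yakimov's theorem in \cite{Y1}.

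The second goal belongs to the orbit method of Hodges and Levasseur \cite{HL}. The primitive ideals of $R_q[G]$ were put in bijection with the symplectic leaves of $G$ by Joseph \cite{Jo1} and by Hodges, Levasseur and Toro \cite{HLT}; see also \cite{Y3}. Goodearl conjectured in \cite{G2} that there is such a bijection which is a homeomorphism and extends to prime ideals. To our knowledge, this was established only for $SL_2$ and $SL_3$ (\cite{G2,BG2,F}).

\begin{theorem}[Theorem \ref{th:spec}]
For simply connected $G$, the space $\Spec R_q[G]$ is homeomorphic to the space of Poisson prime ideals of $\CC[G]$.
\end{theorem}

Here the proof shows that, after a localization, prime ideals and Poisson prime ideals are the same subspaces when written in the dual canonical basis. It depends on the known stratifications of the two spectra and on a theorem of Kimura \cite{Ki}.

\section{Definitions and main results}\label{sec:main}

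Let $G\ne 1$ be a connected complex semisimple group with maximal torus $T$ and Weyl group $W$. Let $\Lambda$ be the character lattice of $T$ and $P\supset\Lambda$ the weight lattice. Denote by $\alpha_i,\alpha_i^\vee,\omega_i,s_i$ ($i\in I$) the simple roots, simple coroots, fundamental weights and simple reflections, and put $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Normalize the invariant form by $(\lambda,\alpha_i)=d_i\langle\lambda,\alpha_i^\vee\rangle$, with $d_i=1$ for the shortest roots of each simple factor, and put $q_i=q^{d_i}$.

Let $U$ be the quantized enveloping algebra with the usual generators $E_i,F_i,K_i^{\pm1}$, halves $U^\pm$, and the coproduct
$$\Delta(E_i)=E_i\otimes K_i^{-1}+1\otimes E_i,\quad \Delta(F_i)=F_i\otimes 1+K_i\otimes F_i,\quad \Delta(K_i)=K_i\otimes K_i\ .$$
By a module we mean a finite-dimensional $U$-module $V=\bigoplus_{\lambda\in\Lambda}V_\lambda$ with $K_i$ acting on $V_\lambda$ by $q^{(\lambda,\alpha_i)}$. The Hopf algebra $R=R_q[G]\subset U^*$ is spanned by the matrix coefficients $c_{\xi,v}$ ($\xi\in V^*$, $v\in V$), with $c_{\xi,v}c_{\xi',v'}=c_{\xi\otimes\xi',v\otimes v'}$. We say that $c_{\xi,v}$ has \emph{biweight} $(\mu,\nu)$ if $\xi\in (V_\mu)^*$ and $v\in V_\nu$.

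For words $\ii=(i_1,\dots,i_m)$ and $\jj=(j_1,\dots,j_n)$ in $I$, let $\cL_{\jj,\ii}$ be the quantum torus generated by $t_1^{\pm1},\dots,t_m^{\pm1}$, $u_1^{\pm1},\dots,u_n^{\pm1}$ and the group algebra $\CC[\Lambda]=\bigoplus\CC h_\lambda$. The $t$'s commute with the $u$'s, and
\begin{equation}\label{eq:torus}
\begin{aligned}
t_\ell t_k&=q^{(\alpha_{i_k},\alpha_{i_\ell})}t_kt_\ell\quad(k<\ell), & h_\lambda t_k&=q^{(\lambda,\alpha_{i_k})}t_kh_\lambda,\\
u_\ell u_k&=q^{(\alpha_{j_k},\alpha_{j_\ell})}u_ku_\ell\quad(k<\ell), & h_\lambda u_k&=q^{(\lambda,\alpha_{j_k})}u_kh_\lambda.
\end{aligned}
\end{equation}
We give $h_\lambda,u_k,t_k$ the biweights $(\lambda,\lambda)$, $(-\alpha_{j_k},0)$, $(0,-\alpha_{i_k})$. Put $\exp_p(x)=\sum_k x^k/(k)_p!$, where $(k)_p=1+p+\dots+p^{k-1}$, and let $1_\lambda$ be the projection onto $V_\lambda$. In $\End(V)\otimes\cL_{\jj,\ii}$ define $\bH=\sum_\lambda h_\lambda1_\lambda$ and
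$$\bE_\ii=\exp_{q_{i_1}^2}(t_1E_{i_1})\cdots\exp_{q_{i_m}^2}(t_mE_{i_m}),\quad
\bF_\jj=\exp_{q_{j_n}^{-2}}(u_nF_{j_n})\cdots\exp_{q_{j_1}^{-2}}(u_1F_{j_1})\ .$$
The \emph{two-sided Feigin map} $\Psi_{\jj,\ii}:R\to\cL_{\jj,\ii}$ is given by
$$\Psi_{\jj,\ii}(c_{\xi,v})=\xi(\bF_\jj\,\bH\,\bE_\ii\, v)\ .$$

\begin{theorem}\label{th:feigin}
(a) $\Psi_{\jj,\ii}$ is an algebra homomorphism preserving biweights.

(b) If $\ii$ and $\jj$ are reduced, then its image generates the skew field $\Frac\cL_{\jj,\ii}$.

(c) If both are reduced words for the longest element $w_0\in W$, then $\Psi_{\jj,\ii}$ is injective.
\end{theorem}

This is essentially known: the one-sided statements are in \cite{B,Jo2,BR}, and two-sided products of this kind appear in \cite{MV}. We prove it in Section \ref{sec:feigin}, since we need it for every $q$ which is not a root of unity.

Next we describe three families of isomorphisms. First, $(a,b)\in T\times T$ acts on the component of biweight $(\mu,\nu)$ by $\mu(a)\nu(b)$. The kernel of this action is the antidiagonal copy of $Z(G)$. We call the resulting maps \emph{torus automorphisms}.

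Second, let $S\subset I$ be a union of connected components of the Dynkin diagram, so that $U=U_S\otimes U_{I\setminus S}$. Let $\tau$ be the anti-automorphism of $U_S$ given by
$$\tau(K_i)=K_i,\quad\tau(E_i)=K_i^{-1}F_i,\quad\tau(F_i)=E_iK_i\ .$$
The \emph{transposition} along $S$ is $\tau_S(f)=f\circ(\tau\otimes\mathrm{id})$.

Third, let $(G',q')$ be another pair, whose data we mark by primes. A \emph{similarity} $(G,q)\to(G',q')$ is an isomorphism $\psi:\Lambda\to\Lambda'$ for which there are a sign $\varepsilon$ and a bijection $I\to I'$, $i\mapsto i'$, such that for all $\lambda\in\Lambda$ and $i\in I$:
\begin{equation}\label{eq:similarity}
\psi(\alpha_i)=\varepsilon\alpha_{i'},\quad\langle\psi\lambda,\alpha_{i'}^\vee\rangle=\varepsilon\langle\lambda,\alpha_i^\vee\rangle,\quad (q')^{(\psi\lambda,\alpha_{i'})}=q^{(\lambda,\alpha_i)}\ .
\end{equation}

\begin{lemma}\label{le:standard}
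(a) Each $\tau_S$ is an algebra automorphism of $R_q[G]$.

(b) Each similarity $\psi$ defines a Hopf algebra isomorphism $\theta_\psi:R_q[G]\to R_{q'}[G']$ which changes biweights by $(\mu,\nu)\mapsto(\psi\mu,\psi\nu)$.
\end{lemma}

\begin{maintheorem}\label{th:main}
Every isomorphism of $\CC$-algebras $R_q[G]\to R_{q'}[G']$ factors uniquely as $\theta_\psi\circ\tau_S\circ\kappa$, where $\psi$ is a similarity and $\kappa$ is a torus automorphism.
\end{maintheorem}

\begin{corollary}\label{cor:aut}
The group $\Aut R_q[G]$ is as in Theorem \ref{th:aut intro}. Its three factors consist of the torus automorphisms, the transpositions, and the $\theta_\psi$ for diagram automorphisms $\psi$ preserving $\Lambda$.
\end{corollary}

\begin{corollary}\label{cor:iso}
The following are equivalent:

(a) $R_q[G]\cong R_{q'}[G']$ as algebras;

(b) $R_q[G]\cong R_{q'}[G']$ as Hopf algebras;

(c) $G\cong G'$, and either $q'=q^{\pm1}$, or $q'=-q^{\pm1}$ and $G$ is a direct product of groups $SO_{2n+1}$, $n\ge1$.
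\end{corollary}

We prove these four statements in Section \ref{sec:proof main}.

Finally, equip $\CC[G]$ with the standard Poisson bracket, which is the semiclassical limit of $R_q[G]$ at $q=1$. Give the set of its Poisson prime ideals the Zariski topology.

\begin{theorem}\label{th:spec}
Let $G$ be simply connected. There is a $T\times T$-equivariant homeomorphism from $\Spec R_q[G]$ onto the space of Poisson prime ideals of $\CC[G]$. It matches the primitive ideals with the Poisson primitive ideals.
\end{theorem}

We prove Theorem \ref{th:spec} in Section \ref{sec:spec}.

\section{Two-sided Feigin homomorphisms and proof of Theorem \ref{th:feigin}}\label{sec:feigin}

For (a), we must show that $g=\bF_\jj\bH\bE_\ii$ is grouplike, that is, $g$ acts on $V\otimes V'$ as $g^{(1)}g^{(2)}$. Here the superscript indicates the tensor factor. Recall that $\exp_p(x+y)=\exp_p(x)\exp_p(y)$ if $yx=pxy$. Hence
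\begin{align*}
\Delta\exp_{q_i^2}(t_kE_i)&=\exp_{q_i^2}(t_kE_i\otimes K_i^{-1})\,\exp_{q_i^2}(t_k\cdot1\otimes E_i),\\
\Delta\exp_{q_j^{-2}}(u_kF_j)&=\exp_{q_j^{-2}}(u_kF_j\otimes1)\,\exp_{q_j^{-2}}(u_kK_j\otimes F_j).
\end{align*}
Let $k<\ell$. By \eqref{eq:torus}, $t_k\cdot1\otimes E_{i_k}$ commutes with $t_\ell E_{i_\ell}\otimes K_{i_\ell}^{-1}$, and $u_\ell K_{j_\ell}\otimes F_{j_\ell}$ commutes with $u_kF_{j_k}\otimes1$. Therefore
$$\Delta(\bE_\ii)=\tilde\bE\,\bE_\ii^{(2)},\qquad\Delta(\bF_\jj)=\bF_\jj^{(1)}\,\tilde\bF\ ,$$
where $\tilde\bE$ and $\tilde\bF$ are obtained from $\bE_\ii$ and $\bF_\jj$ by the substitutions $E_i\mapsto E_i\otimes K_i^{-1}$ and $F_j\mapsto K_j\otimes F_j$. The relations involving $h_\lambda$ give $\bH^{(1)}\bF_\jj^{(2)}=\tilde\bF\bH^{(1)}$ and $\bE_\ii^{(1)}\bH^{(2)}=\bH^{(2)}\tilde\bE$. Since $\bE_\ii^{(1)}$ commutes with $\bF_\jj^{(2)}$, we get
$$g^{(1)}g^{(2)}=\bF_\jj^{(1)}\tilde\bF\cdot\bH^{(1)}\bH^{(2)}\cdot\tilde\bE\,\bE_\ii^{(2)}=\Delta(g)\ .$$
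The assertion on biweights is clear, so (a) is proved.

For a reduced word $\ii$ and $\lambda\in P$ put
$$\lambda_k=s_{i_k}\cdots s_{i_1}\lambda,\quad a_k=\langle\lambda_{k-1},\alpha_{i_k}^\vee\rangle,\quad t^{[\lambda]}=t_1^{a_1}\cdots t_m^{a_m}\ .$$
Define $u^{[\lambda]}$ from $\jj$ in the same way. For dominant $\lambda\in P$, let $v_\lambda$ be a highest weight vector of the simple $U$-module $V(\lambda)$, and $\xi_\lambda$ the dual weight vector.

\begin{lemma}\label{le:extremal}
Let $\ii$ be reduced and $\lambda\in P$ dominant.

(a) If $0\le e\le a_m$ and $v\in V(\lambda)$ has weight $\lambda_m+e\alpha_{i_m}$, then $\xi_\lambda(\bE_\ii v)\in\CC\, t^{[\lambda]}t_m^{-e}$. It is nonzero for some such $v$.

(b) If $\ii$ is a reduced word for $w_0$, then the monomials $E_{i_1}^{b_1}\cdots E_{i_m}^{b_m}$ span $U^+$.
\end{lemma}

\begin{proof}
In the right module $V(\lambda)^*$, let $M_k$ be the span of all $\xi_\lambda E_{i_1}^{b_1}\cdots E_{i_k}^{b_k}$. The exponents $a_1,\dots,a_k$ give an extremal vector $\xi_k\ne0$, supported on the weight $\lambda_k$. By induction, $M_k$ is the Demazure module $\xi_kU^-$. Indeed, $M_k$ is $U^-$-stable and contains $\xi_k$. Conversely, $\xi_kU^-$ contains $\xi_{k-1}$, and it is $E_{i_k}$-stable because $\xi_kE_{i_k}=0$. In particular, $M_k$ is supported on weights $\ge\lambda_k$.

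So if exponents $b_1,\dots,b_m$ contribute to $\xi_\lambda(\bE_\ii v)$, then $\lambda_m+(e+b_m)\alpha_{i_m}$ is a weight of $V(\lambda)$ which is $\ge\lambda_{m-1}$. Since $\lambda_{m-1}$ is the top of its $\alpha_{i_m}$-string, $b_m=a_m-e$. Induction on $m$, with $e=0$, gives $b_k=a_k$ for $k<m$. As $\xi_{m-1}E_{i_m}^{a_m-e}\ne0$, this proves (a).

For $w_0$ we have $M_m=V(\lambda)^*$. The map $x\mapsto\xi_\lambda x$ is injective on a given weight space of $U^+$ when $\lambda$ is large. This proves (b).
\end{proof}

The mirror statements hold for $\bF_\jj v_\lambda$. For dominant $\lambda\in\Lambda$ we have
\begin{equation}\label{eq:rows}
\Psi_{\jj,\ii}(c_{\xi_\lambda,v})=h_\lambda\,\xi_\lambda(\bE_\ii v),\qquad\Psi_{\jj,\ii}(c_{\xi,v_\lambda})=\xi(\bF_\jj v_\lambda)\,h_\lambda\ .
\end{equation}
Thus the skew field $D$ generated by the image contains $\CC[\Lambda]$ and the entries of the row $\xi_\lambda\bE_\ii$. Take $\lambda$ regular. Lemma \ref{le:extremal}(a) with $e=0,1$ shows that $t_m\in D$. Multiplying the row by the inverse of the last exponential, we see that $D$ contains the entries of $\xi_\lambda\bE_{(i_1,\dots,i_{m-1})}$. Continuing in this way, we get all $t_k\in D$, and likewise all $u_k\in D$. This proves Theorem \ref{th:feigin}(b).

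In (c), an element of the kernel vanishes on all $U^-1_\lambda U^+$ by Lemma \ref{le:extremal}(b). It is then zero by the triangular decomposition. Theorem \ref{th:feigin} is proved. \qed

\section{Leading parts of isomorphisms}\label{sec:leading}

\subsection{The filtration defined by characters}
Fix a reduced word $\ii_0$ for $w_0$, and identify $R$ with its image in $\cL=\cL_{\ii_0,\ii_0}$. Put
$$x_i=\sum_{k:\,i_k=i}t_k,\qquad y_i=\sum_{k:\,i_k=i}u_k\ .$$
Let $\cX$ be the space of all $\xi(\bE_{\ii_0})$ with $\xi$ in the graded dual of $U^+$. The Drinfeld pairing is nondegenerate (\cite[8.30]{Ja}), so it identifies this dual algebra with $U^+$. Then $\xi\mapsto\xi(\bE_{\ii_0})$ becomes the ordinary Feigin homomorphism $E_i\mapsto x_i$, which is injective by Lemma \ref{le:extremal}(b). Thus $\cX$ is the algebra generated by the $x_i$, with the quantum Serre relations as defining relations. The same holds for the algebra $\cY$ obtained from $\bF_{\ii_0}$, with generators $y_i$. By construction,
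$$R\subset A:=\cY\cdot\CC[\Lambda]\cdot\cX\cong\cY\otimes\CC[\Lambda]\otimes\cX\ .$$
Grade $\cL$ and $A=\bigoplus_{d\ge0}A_d$ by $\deg t_k=\deg u_k=1$ and $\deg h_\lambda=0$. Put $J=R\cap A_{>0}$. Fix a regular dominant $\lambda^\circ\in\Lambda$ and write $h=h_{\lambda^\circ}$.

\begin{lemma}\label{le:filtration}
(a) For $f\in A_d$ and large $N$, both $h^Nf$ and $fh^N$ lie in $J^d$. In particular, $A$ is the Ore localization $R[h^{-1}]$.

(b) The natural map $R/J^d\to A/A_{\ge d}$ is bijective for all $d$.

(c) $J$ is the intersection of the kernels of all algebra homomorphisms $\chi:R\to\CC$.
\end{lemma}

\begin{proof}
By \eqref{eq:rows}, $R$ contains $h_\mu$ for dominant $\mu$, and $J$ contains $hx_i$ and $hy_i$. For large $N$, the elements $h^Nf$ and $fh^N$ are linear combinations of products of one such $h_\mu$ and $d$ elements $hx_i,hy_i$. This proves (a).

Every $\lambda\in\Lambda$ is a weight of some module, so $R/J=\CC[\Lambda]$. Hence $h$ is invertible modulo $J$, and so modulo $J^d$. Together with (a), this gives both injectivity and surjectivity in (b).

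For (c), it suffices to show that every $\chi$ kills $J$. Let $\mathcal S$ be the antipode. The convolution inverse of $\chi$ is $\chi\circ\mathcal S$. Thus $\chi$ defines an invertible operator on each module, and $\chi\circ\mathcal S^2=\chi$. On biweight $(\mu,\nu)$, the map $\mathcal S^2$ acts by $q^{\pm(2\rho,\mu-\nu)}$, where $\rho=\sum\omega_i$. So the operator $\chi$ preserves the highest weight line of $V(\lambda^\circ)$, and therefore $\chi(h)\ne0$. Now $\chi$ extends to $A$, and \eqref{eq:torus} forces $\chi(x_i)=\chi(y_i)=0$. This proves (c).
\end{proof}

For the rest of the section, let $\varphi:R\to R'=R_{q'}[G']$ be an algebra isomorphism. By Lemma \ref{le:filtration}, it extends to a filtered isomorphism of completions $\prod A_d\to\prod A'_d$. It therefore induces a graded isomorphism $\bar\varphi:A\to A'$, which we call its \emph{leading part}.

In degree zero, $\bar\varphi(h_\lambda)\in\CC^\times h_{\psi\lambda}$ for an isomorphism $\psi=\psi_\varphi:\Lambda\to\Lambda'$. The joint eigenspaces in $A_1$ for conjugation by the $h_\lambda$ are
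$$A_{1,i}=\CC[\Lambda]x_i\oplus\CC[\Lambda]y_i\qquad(i\in I)\ .$$
Hence there is a bijection $i\mapsto i'$ such that
\begin{equation}\label{eq:eigen}
\bar\varphi(A_{1,i})=A'_{1,i'},\qquad(q')^{(\psi\lambda,\alpha_{i'})}=q^{(\lambda,\alpha_i)}\ .
\end{equation}

\subsection{Quotients of rank one}
The algebra $A$ has many graded automorphisms which do not come from $R$. We exclude them with the help of the elements $z_i=h_{\alpha_i}x_iy_i$.

\begin{proposition}\label{pr:rank one}
For each $i\in I$ there is a sign $\varepsilon_i$ such that
$$\langle\psi\lambda,\alpha_{i'}^\vee\rangle=\varepsilon_i\langle\lambda,\alpha_i^\vee\rangle\quad(\lambda\in\Lambda),\qquad\bar\varphi(z_i)\in\CC^\times z_{i'}\ .$$
If $R'=R$ and $\psi=\mathrm{id}$, then $\bar\varphi(z_i)=z_i$.
\end{proposition}

\begin{proof}
Abbreviate $x=x_i$, $y=y_i$, $z=z_i$, $\alpha=\alpha_i$, $\omega=\omega_i$ and $p=q_i$. Let $A^{(i)}$ be the quotient of $A$ by the ideal generated by all $x_j,y_j$ with $j\ne i$. It has the basis $h_\lambda x^ky^\ell$, so we may also view it as a subalgebra of $A$. Let $B$ be the image of $R$ in $A^{(i)}$. By \eqref{eq:rows} and Lemma \ref{le:filtration}(a), the map $R\to B$ is $\Psi_{(i),(i)}$.

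Define the \emph{charge} of $h_\lambda x^ky^\ell$ to be $\langle\lambda,\alpha^\vee\rangle-k-\ell$. The monomials of charge $0$ span a commutative domain $C$ containing $z$. Let $\gamma$ be the automorphism of $C$ which acts by $p^d$ in degree $d$. Then \eqref{eq:torus} gives
\begin{equation}\label{eq:charge}
fe=\gamma^m(e)f\qquad\text{for $e\in C$ and $f$ of charge $m$.}
\end{equation}
Put $\delta(z)=(1+p^{-1}z)(1+pz)$. We need the following description of $B$.

\begin{lemma}\label{le:B}
(a) $B=\bigoplus_{m\in\ZZ}B^m$ is graded by charge, all $B^m$ are nonzero, and $B^0=C$.

(b) $B^2B^{-2}=\delta(z)C$ and $B^{-2}B^2=\delta(p^{-4}z)C$.

(c) $C$ is the span of the normal elements of $B$.
\end{lemma}

\begin{proof}
The space $B$ is spanned by the entries of $\exp_{p^{-2}}(yF_i)\bH\exp_{p^2}(xE_i)$ in the simple $\Lambda$-graded modules over $\langle E_i,F_i,K_i^{\pm1}\rangle$. Every highest weight $\lambda\in\Lambda$ with $\langle\lambda,\alpha^\vee\rangle\ge0$ occurs, since $\lambda$ is an extremal weight of a simple $U$-module.

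First let $\Lambda=P$. Each of these modules is a summand of a tensor product of a one-dimensional module and copies of the two-dimensional module of highest weight $\omega$. By the computation in Section \ref{sec:feigin}, $B$ is generated by the $h_\lambda$ with $\langle\lambda,\alpha^\vee\rangle=0$ and by
\begin{equation}\label{eq:abcd}
\mathsf a=h_\omega,\quad\mathsf b=h_\omega x,\quad\mathsf c=yh_\omega,\quad\mathsf d=h_{\omega-\alpha}(1+p^{-1}z)\ .
\end{equation}
These $h_\lambda$ together with $\mathsf b,\mathsf c$ generate $C$, and $\mathsf{ad},\mathsf{da}\in C$. Hence $B^m=C\mathsf a^m$ and $B^{-m}=\mathsf d^mC$ for $m\ge0$. As $\mathsf d^2=h_{2\omega-2\alpha}\delta(z)$, we get
$$B^2=Ch_\alpha,\qquad B^{-2}=h_{-\alpha}\delta(z)C\ .$$
For general $\Lambda$, the algebra $B$ is the trivial component of the preceding one for its grading by $P/\Lambda$. So these two formulas and $B^0=C$ remain valid. Also $h_\alpha x\in B^1$. This proves (a) and (b).

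The monomials of $C$ are normal by \eqref{eq:charge}. Conversely, let $f\ne0$ be normal, so that $fg=\sigma(g)f$ for an automorphism $\sigma$ of $B$. Comparing highest and lowest charges shows that $\sigma$ preserves each $B^m$. If $f$ has a nonzero component of charge $m$, then $\sigma(z)=p^{2m}z$ by \eqref{eq:charge}. By (b), $\delta(p^{2m}z)$ is then $\delta(z)$ times a unit of $C$. Units of $C$ have degree $0$, so $\delta(p^{2m}z)=\delta(z)$ and $m=0$. The lemma is proved.
\end{proof}

Let $B',C',\gamma',\delta'$ be the objects attached to $i'$. We claim that $\varphi$ descends to an isomorphism $B\to B'$. Let $j\ne i$, and suppose that $\varphi(x_j)$ has nonzero image in the completion of $(A')^{(i')}$, with lowest term of degree $d$. Conjugation by $h_{\psi\lambda}$ multiplies this term by $q^{(\lambda,\alpha_j)}$. By \eqref{eq:eigen}, it also multiplies it by $q^{d(\lambda,\alpha_i)}$. This gives $\alpha_j=d\alpha_i$, which is absurd. The same argument applies to $y_j$ and to $\varphi^{-1}$. So $\varphi$ induces a filtered isomorphism of the completions of $A^{(i)}$ and $(A')^{(i')}$, and the claim follows. We keep the name $\varphi$ for the induced map.

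By Lemma \ref{le:B}(c), $\varphi(C)=C'$. Let $f\in B^m$, and suppose that $\varphi(f)$ has a nonzero component of charge $k$. Then \eqref{eq:charge} gives $\varphi\gamma^m\varphi^{-1}=(\gamma')^k$. Since $\gamma'$ has infinite order, $k$ depends only on $m$, and $m\mapsto k$ is an automorphism of $\ZZ$. Thus $\varphi(B^m)=(B')^{\varepsilon_im}$ for a sign $\varepsilon_i$. Apply this to $h_\lambda\in B$ with $\langle\lambda,\alpha^\vee\rangle\ge0$ and take the term of degree $0$. This gives the first assertion of the proposition.

By Lemma \ref{le:B}(b), $\delta(\varphi(z))=e\cdot\delta'(\zeta z_{i'})$, where $e$ is a unit of $C'$ and $\zeta\in\CC^\times$, with $\zeta=1$ if $\varepsilon_i=1$. The terms of degree $0$ give $e=1$, and those of degree $2$ give
$$(p+p^{-1})\bar\varphi(z)=\zeta\,\big(q'_{i'}+(q'_{i'})^{-1}\big)z_{i'}\ .$$
Both brackets are nonzero. If $R'=R$ and $\psi=\mathrm{id}$, then $i'=i$ and $\varepsilon_i=1$, so $\bar\varphi(z)=z$. The proposition is proved.
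\end{proof}

\subsection{The shape of the leading part}

\begin{proposition}\label{pr:leading}
(a) There is a union $S(\varphi)$ of components of the Dynkin diagram with the following property. Up to unit factors from $\CC[\Lambda']$, the pair $(\bar\varphi(x_i),\bar\varphi(y_i))$ equals $(x_{i'},y_{i'})$ for $i\notin S(\varphi)$ and $(y_{i'},x_{i'})$ for $i\in S(\varphi)$.

(b) $\psi$ is a similarity.

(c) If $R'=R$, $\psi=\mathrm{id}$ and $S(\varphi)=\emptyset$, then $\bar\varphi$ is the leading part of a torus automorphism.
\end{proposition}

\begin{proof}
The elements $\bar\varphi(x_i)$ and $\bar\varphi(y_i)$ are linear forms in $x_{i'},y_{i'}$ over $\CC[\Lambda']$. By Proposition \ref{pr:rank one}, their product is a unit times $x_{i'}y_{i'}$. The coefficients of $x_{i'}^2$ and $y_{i'}^2$ vanish, so one form is a unit times $x_{i'}$ and the other is a unit times $y_{i'}$. This defines a subset $S(\varphi)\subset I$.

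Let $i\ne j$, $f\in\{x_i,y_i\}$ and $g\in\{x_j,y_j\}$. Consider the least $n$ for which the elements $f^kgf^{n-k}$, $0\le k\le n$, are linearly dependent. It equals $1-a_{ij}$ if $f,g$ both lie in $\cX$ or both lie in $\cY$, and it equals $1$ otherwise. It does not change when $f$ and $g$ are multiplied by units of $\CC[\Lambda]$. Hence $a_{i'j'}=a_{ij}$, and adjacent vertices lie both inside or both outside $S(\varphi)$. This proves (a), and it also shows that $d_{i'}=d_i$.

Now \eqref{eq:eigen} with $\lambda=\alpha_i$ reads $(q')^{2\varepsilon_id_i}=q^{2d_i}$. So $(q')^{12\varepsilon_i}=q^{12}$, and $\varepsilon=\varepsilon_i$ does not depend on $i$. The weights $\psi(\alpha_j)$ and $\varepsilon\alpha_{j'}$ have the same pairing with every simple coroot, hence are equal. This proves (b).

In (c), write $\bar\varphi(x_i)=c_ih_{\mu_i}x_i$ and $\bar\varphi(y_i)=c_i'h_{\nu_i}y_i$ with $c_i,c_i'\in\CC^\times$. Applying $\bar\varphi$ to $x_iy_j=y_jx_i$ gives
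$$(\mu_i,\alpha_j)=(\nu_j,\alpha_i)\qquad\text{for all }i,j\ .$$
Let $i\ne j$ and $n=1-a_{ij}$. Up to a left factor independent of $k$, the map $\bar\varphi$ multiplies $x_i^kx_jx_i^{n-k}$ by $q^{k((\mu_i,\alpha_j)-(\mu_j,\alpha_i))}$. The Serre relation is the only linear relation among these elements, and its coefficients are nonzero. Therefore $(\mu_i,\alpha_j)=(\mu_j,\alpha_i)$. The two identities give $\mu_j=\nu_j$. On the other hand, $\bar\varphi(z_j)=z_j$ gives $\mu_j+\nu_j=0$. Thus $\mu_j=\nu_j=0$.

Finally, write $\bar\varphi(h_\lambda)=\lambda(e)h_\lambda$ with $e\in T$. Then $\bar\varphi(z_i)=z_i$ means that $\alpha_i(e)c_ic_i'=1$. Choose $b\in T$ with $\alpha_i(b)=c_i^{-1}$ for all $i$. The element $(eb^{-1},b)\in T\times T$ acts on $h_\lambda,x_i,y_i$ exactly as $\bar\varphi$ does. The proposition is proved.
\end{proof}

\section{Proof of Theorem \ref{th:main} and Corollaries \ref{cor:aut} and \ref{cor:iso}}\label{sec:proof main}

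\subsection{Proof of Lemma \ref{le:standard}}
The map $\tau\otimes\mathrm{id}$ is an involutive coalgebra automorphism of $U$, so its adjoint is multiplicative. Write $V(\lambda)=V_S\otimes V_{I\setminus S}$. The space $V_S^*$, with $U_S$ acting through $\tau$, is a simple module with the same weights as $V_S$. Hence $\tau_S$ preserves the space of matrix coefficients of $V(\lambda)$. This proves (a).

Let $\psi$ be a similarity. The last condition of \eqref{eq:similarity} says that
\begin{equation}\label{eq:q}
\big((q')^\varepsilon/q\big)^{(\lambda,\alpha_i)}=1\qquad(\lambda\in\Lambda,\ i\in I)\ .
\end{equation}
In particular $(q'_{i'})^\varepsilon=\pm q_i$, and the minus sign forces all $a_{ij}$, $j\in I$, to be even. So the Serre relations of $U$ and $U'$ have the same coefficients. Define $U'\to U$ by $K_{i'}\mapsto K_i$ and
$$(E_{i'},F_{i'})\mapsto\begin{cases}(E_i,\ \pm F_i)&\text{if }\varepsilon=1,\\(K_i^{-1}F_i,\ \pm E_iK_i)&\text{if }\varepsilon=-1,\end{cases}$$
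with the signs chosen to preserve the relation for $[E_{i'},F_{i'}]$. The remaining relations and the coproduct are preserved; for the Serre relations, note that $K_i^{-1}F_i$ and $E_iK_i$ are, up to sign, the antipodes of $F_i$ and $E_i$. Pulling back a module along this Hopf algebra isomorphism turns the weight $\lambda$ into $\psi\lambda$. Its adjoint is the required $\theta_\psi$. \qed

\subsection{Proof of Theorem \ref{th:main}}
The transposition $\tau_S$ does not change the values of $f\in R$ on monomials in the $K_i$, so it is the identity on $R/J$. It changes the sign of the $S$-component of the difference $\mu-\nu$ of a biweight. This difference is $\alpha_i$ on $\CC[\Lambda]x_i$ and $-\alpha_i$ on $\CC[\Lambda]y_i$. Hence $S(\tau_S)=S$.

It follows that a factorization $\varphi=\theta_\psi\tau_S\kappa$ must have $\psi=\psi_\varphi$ and $S=S(\theta_\psi^{-1}\varphi)$. This proves uniqueness.

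Conversely, given $\varphi$, define $\psi$ and $S$ by these formulas, using Proposition \ref{pr:leading}(a),(b). By Proposition \ref{pr:leading}(c), there is a torus automorphism $\kappa$ such that $\varphi_0=\kappa^{-1}\tau_S\theta_\psi^{-1}\varphi$ has leading part $\mathrm{id}$. In other words, for $0\ne f\in R\subset\cL$, the lowest degree occurring in $\varphi_0(f)-f$ exceeds the lowest degree occurring in $f$.

A central monomial $u_1^{b_1}\cdots u_m^{b_m}h_\lambda t_1^{a_1}\cdots t_m^{a_m}$ of $\cL$ commutes with all $h_\mu$. So $\sum(a_k+b_k)\alpha_{i_k}=0$, and its degree is $0$. Moreover, $R$ generates $\Frac\cL$ by Theorem \ref{th:feigin}(b). Thus Theorem \ref{th:rigidity} applies, and $\varphi_0$ fixes every element of $R\cap A_d$, for each $d$. For any $f\in R$ and large $N$, the element $h^Nf$ is a sum of such elements by Lemma \ref{le:filtration}(a). Since $h$ is also fixed, $\varphi_0(f)=f$. Theorem \ref{th:main} is proved. \qed

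\subsection{Proof of Corollaries \ref{cor:aut} and \ref{cor:iso}}
The first two conditions of \eqref{eq:similarity} say that $\varepsilon\psi$ is an isomorphism of based root data. Taking $\lambda=\alpha_i$ with $d_i=1$ in \eqref{eq:q}, we get $(q')^\varepsilon=\pm q$. The minus sign is allowed exactly when all $(\lambda,\alpha_i)$ are even. By inspection of the Cartan matrices, this means that every component has type $B_n$, $n\ge1$, and that $\Lambda$ is the root lattice. Corollary \ref{cor:iso} follows.

If $(G',q')=(G,q)$, then $\varepsilon=1$, and the similarities form the group $\Out(G)$. The $\theta_\psi$ are then induced by permutations of the generators of $U$. They permute the transpositions, which form a group $(\ZZ/2)^c$. Both families act linearly on biweights, so they normalize the torus automorphisms. Corollary \ref{cor:aut} follows. \qed

\section{Dual canonical bases and proof of Theorem \ref{th:spec}}\label{sec:spec}

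Let $G$ be simply connected. In this section we also allow $q=1$, and then $R=\CC[G]$. In that case the words \emph{ideal}, \emph{prime}, \emph{primitive} and \emph{central} are meant in the Poisson sense, and $\Psi_{\jj,\ii}$ is the pullback along the product map $\CC^n\times T\times\CC^m\to G$. Being a semiclassical limit, it is a Poisson map for the log-canonical bracket given by the exponents in \eqref{eq:torus}. Section \ref{sec:feigin} remains valid, and $A=\cY\,\CC[\Lambda]\,\cX=R[h^{-1}]$ is the coordinate ring of the big cell. The word \emph{graded} now refers to biweights.

\subsection{Strata and their centers}
We use the following known results.

\begin{proposition}\label{pr:strata}
(a) $R$ is noetherian and has at most $|W|^2$ graded primes.

(b) The largest graded ideal contained in a prime is prime.

(c) Let $\mathfrak I$ be a graded prime with $R/\mathfrak I$ a domain. Let $R_{\mathfrak I}$ be the localization of $R/\mathfrak I$ at all nonzero homogeneous elements, and $Z$ its center. Send $\pp\in\Spec Z$ to the preimage of $\pp R_{\mathfrak I}$ in $R$. This is a bijection onto the set of primes whose largest graded subideal is $\mathfrak I$. The primitive ones among them correspond to the maximal $\pp$.
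\end{proposition}

For $q\ne1$, part (a) is in \cite{Jo1,HLT}, and (b), (c) are the stratification theorem of \cite{GL}; see \cite[II.2, II.8]{BG1}. For $q=1$, part (a) holds because the $T$-orbits of symplectic leaves are the double Bruhat cells (\cite{HLT,KZ}), and (b), (c) are in \cite{G1}.

Choose a reduced word for each element of $W$. For $w\in W\times W$ with chosen words $(\jj,\ii)$, write $\Psi_w:R\to\cL_w$ for $\Psi_{\jj,\ii}$. Its kernel is a graded prime. These kernels are distinct. Indeed, for regular dominant $\lambda$, the proof of Lemma \ref{le:extremal} shows that $\lambda_m$ is the lowest weight of a vector $v$ with $\Psi_w(c_{\xi_\lambda,v})\ne0$, and similarly for $\jj$. By Proposition \ref{pr:strata}(a), there are no other graded primes. Denote by $R_w$ and $Z_w$ the corresponding localization and its center.

\begin{lemma}\label{le:center}
The algebra $Z_w$ is spanned by the central monomials of $\cL_w$. Each of them is a scalar multiple of some $u^{[\mu^-]}h_\lambda t^{[\mu^+]}$ with $\lambda,\mu^\pm\in P$.
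\end{lemma}

\begin{proof}
Let $u_1^{b_1}\cdots u_n^{b_n}h_\lambda t_1^{a_1}\cdots t_m^{a_m}$ be central. Put $|a|=\sum a_k\alpha_{i_k}$, $|b|=\sum b_k\alpha_{j_k}$, and
$$\eta_k=\tfrac12(\lambda+|a|)-\sum_{\ell\le k}a_\ell\alpha_{i_\ell}\ .$$
By \eqref{eq:torus}, commutation with $t_k$ means that $a_k=\langle\eta_{k-1},\alpha_{i_k}^\vee\rangle$, that is, $\eta_k=s_{i_k}\eta_{k-1}$. It follows that $\langle\eta_0,\alpha_i^\vee\rangle\in\ZZ$ for every letter $i$ of $\ii$. Choose $\mu^+\in P$ with the same pairings for these letters. Then $t_1^{a_1}\cdots t_m^{a_m}=t^{[\mu^+]}$, and the $u_k$ are treated in the same way. By Lemma \ref{le:extremal}(a) and \eqref{eq:rows}, such monomials lie in $R_w$.

Commutation with all $h_\mu$ gives $|a|+|b|=0$. If the biweight $(\lambda-|b|,\lambda-|a|)$ is zero, we get $\lambda=|a|=|b|=0$. Then $\eta_0=0$, so all $a_k$ vanish, and likewise all $b_k$. Thus distinct monomials of $\cL_w$ differ in biweight or in their commutation with some generator. Hence $\cL_w$ has no proper nonzero graded ideals.

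Now let $z\in Z_w$ be homogeneous. It is central in $\Frac\cL_w$ by Theorem \ref{th:feigin}(b). So $\{f\in\cL_w:zf\in\cL_w\}$ is a nonzero graded ideal, and $z\in\cL_w$. The lemma is proved.
\end{proof}

The map $\Psi_w$ extends to $A=R[h^{-1}]$. Put $M_w=Z_w\Psi_w(A)\subset R_w$. Every nonzero homogeneous element of $Z_w$ is invertible, so the graded $Z_w$-module $M_w$ is a direct summand of $R_w$. Hence $\pp R_w\cap M_w=\pp M_w$. For $\pp\in\Spec Z_w$ put
\begin{equation}\label{eq:primes}
\mathfrak P(w,\pp)=\{f\in A:\Psi_w(f)\in\pp M_w\}\ .
\end{equation}
By Proposition \ref{pr:strata}, the ideals $\mathfrak P(w,\pp)\cap R$ are all the primes of $R$, each listed once. Since $\mathfrak P(w,\pp)$ is generated by its intersection with $R$, they satisfy the same inclusions as the ideals \eqref{eq:primes}.

\subsection{A common basis}
Replace $q$ by an indeterminate $\hat q$, and work over $\mathcal A=\ZZ[\hat q^{\pm1/2}]$. The \emph{bar involution} of the torus \eqref{eq:torus} is the anti-automorphism which fixes $t_k,u_k,h_\lambda$ and inverts $\hat q^{1/2}$. Let $\bB$ be the dual canonical basis. It is an $\mathcal A$-basis of the graded dual of the divided power form of $U^+$. For $b\in\bB$, let $|b|$ be the weight on which $b$ is supported, and put $b_\ii(t)=b(\bE_\ii)$.

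\begin{proposition}\label{pr:basis}
After rescaling the elements of $\bB$ by powers of $\hat q^{1/2}$, the following hold for all reduced words $\ii$:

(a) Each $b_\ii(t)$ is bar-invariant.

(b) The nonzero $b_\ii(t)$ have pairwise distinct lexicographically leading monomials, whose coefficients are powers of $\hat q^{1/2}$.

(c) If $b_\ii(t)\ne0$ and $\mu\in P$ is dominant, then $t^{[\mu]}b_\ii(t)\in\hat q^{\ZZ/2}\,b'_\ii(t)$ for some $b'\in\bB$.
\end{proposition}

Part (b) is the string parametrization of Demazure crystals (\cite{BZ,Ka}), and (c) is Kimura's theorem \cite[Theorem 6.18]{Ki}. Parts (a) and (c) are stated in this language in \cite[Section 2]{BR}. One passes to our conventions by the anti-involution of $U^+$ fixing the $E_i$, which preserves the canonical basis.

For $b,b'\in\bB$ and $\lambda\in\Lambda$ put
$$[b,\lambda,b']_w=\hat q^{(\lambda,|b|-|b'|)/2}\,b_\jj(u)\,h_\lambda\,b'_\ii(t)\ .$$
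These elements are bar-invariant. Let $\bB_w$ be the set of the nonzero ones. Let $\cZ_w$ be the group of bar-invariant central monomials with coefficient in $\hat q^{\ZZ/2}$. We specialize $\hat q^{1/2}$ either to a fixed square root of $q$ or to $1$.

\begin{lemma}\label{le:independent}
In both specializations, the distinct elements of the set $\cZ_w\bB_w$ are linearly independent.
\end{lemma}

\begin{proof}
For $\bB_w$ itself this follows from Proposition \ref{pr:basis}(b). Take finitely many elements of $\cZ_w\bB_w$, and multiply them by $u^{[\mu]}t^{[\mu]}$ with $\mu$ sufficiently dominant. By Lemma \ref{le:center} and Proposition \ref{pr:basis}(c), each becomes a power of $\hat q^{1/2}$ times an element of $\bB_w$. If two of them give the same element of $\bB_w$, they differ by a power of $\hat q^{1/2}$. Both are bar-invariant, because $\cZ_w$ is central, so they are equal. The lemma is proved.
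\end{proof}

\subsection{Conclusion of the proof}
We mark the two specializations by the superscripts $q$ and $1$. For $\jj=\ii=\ii_0$, the elements $[b,\lambda,b']$ specialize to a basis of $A^q$ and to a basis of $A^1$. Let $\Theta:A^q\to A^1$ be the linear isomorphism matching these bases. It preserves biweights.

In both cases $\Psi_w$ sends $[b,\lambda,b']$ to $[b,\lambda,b']_w$. For $q\ne1$, this is because the maps $\xi(\bE_{\ii_0})\mapsto\xi(\bE_\ii)$ are algebra homomorphisms which agree with $\Psi_w$ on the $x_i$, and similarly for the $y_i$. For $q=1$, both sides are pullbacks of one function on the big cell.

By Lemmas \ref{le:center} and \ref{le:independent}, both $Z_w^q$ and $Z_w^1$ are the group algebra $\CC[\cZ_w]$, and both $M_w^q$ and $M_w^1$ have the basis $\cZ_w\bB_w$. Matching these bases gives an isomorphism of $\CC[\cZ_w]$-modules $\Theta_w:M_w^q\to M_w^1$ with $\Theta_w\Psi_w=\Psi_w\Theta$. Therefore \eqref{eq:primes} gives
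$$\Theta\big(\mathfrak P^q(w,\pp)\big)=\mathfrak P^1(w,\pp)\qquad\text{for all $w$ and all }\pp\in\Spec\CC[\cZ_w]\ .$$
The single map $\Theta$ serves all $w$. So the resulting bijection between the two spectra preserves inclusions in both directions. By noetherianity, the closed sets of either spectrum are the finite unions of sets $\{\mathfrak P':\mathfrak P'\supset\mathfrak P\}$. For $q=1$ we use here that the minimal primes over a Poisson ideal are Poisson. Hence the bijection is a homeomorphism. It is equivariant because $\Theta$ is graded, and it matches primitive ideals by Proposition \ref{pr:strata}(c). Theorem \ref{th:spec} is proved. \qed

\section{Example}

Let $G=SL_2$. Then $A$ is generated by $h^{\pm1},x,y$ with $hx=qxh$, $hy=qyh$ and $xy=yx$. The subalgebra $R$ is generated by the entries of
$$\begin{pmatrix}\mathsf a&\mathsf b\\\mathsf c&\mathsf d\end{pmatrix}=\begin{pmatrix}1&0\\y&1\end{pmatrix}\begin{pmatrix}h&0\\0&h^{-1}\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix},$$
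and $J=(\mathsf b,\mathsf c)$. Corollary \ref{cor:aut} gives $\Aut R\cong(\CC^\times)^2\rtimes\ZZ/2$, in agreement with \cite{AC}. For the open stratum, $\cZ_w$ is generated by $xy^{-1}$, and $\Theta$ sends the ideal $(x-\zeta y)$ of $A^q$ to the ideal $(x-\zeta y)$ of $A^1$.

The assignment $h\mapsto h$, $x\mapsto(1+h)x$, $y\mapsto(1+h)y$ is an injective endomorphism of $A$. It preserves $R$, since it sends $\mathsf d$ to $\mathsf d+(1+q+\mathsf a)\mathsf{bc}$. It is not surjective on $J/J^2$. So Theorem \ref{th:main} does not extend to injective homomorphisms.

For $n\ge3$, Corollary \ref{cor:aut} gives $\Aut R_q[SL_n]\cong(\CC^\times)^{2n-2}\rtimes(\ZZ/2)^2$.

\section{Appendix: Rigidity of subalgebras of quantum tori}

Let $\cL$ be a quantum torus over $\CC$ with monomial basis $t^a$, $a\in\ZZ^n$, and relations $t^at^b=q^{\Omega(a,b)}t^bt^a$. Here $\Omega$ is an integral skew-symmetric form and $q$ is not a root of unity. Grade $\cL$ by an additive map $\deg:\ZZ^n\to\ZZ$ which vanishes on $\ker\Omega$. Let $\ord f$ be the lowest degree occurring in $f$, with $\ord0=\infty$.

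\begin{theorem}\label{th:rigidity}
Let $R\subset\cL$ be a subalgebra which generates the skew field $D=\Frac\cL$. Let $\varphi$ be an automorphism of $R$ such that $\ord(\varphi(f)-f)>\ord f$ for all $0\ne f\in R$. Then $\varphi$ fixes every homogeneous element of $R$.
\end{theorem}

\begin{proof}
Since $\cL$ has finite Gelfand--Kirillov dimension, $R$ is an Ore domain. So $D=\Frac R$, and $\varphi$ extends to $D$.

Fix an injective additive map $\eta:\ZZ^n\to\RR$, and put $\ell_r=\eta+r\deg$ for $r\in\RR$. For $0\ne f\in\cL$, let $\nu_r(f)$ be the minimum of $\ell_r$ on the exponents of $f$, and $\ini_r(f)$ the sum of the terms attaining it. Then $\nu_r$ and $\ord$ extend to valuations of $D$, and $\ini_r$ extends to a group homomorphism $D^\times\to D^\times$. Passing to a common denominator, we see that for $f,g\in D^\times$
\begin{equation}\label{eq:initial}
\ini_r(f)=\ini_r(g)\iff\nu_r(f-g)>\nu_r(f)\ .
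\end{equation}
For fixed $f\in D^\times$, the function $r\mapsto\nu_r(f)$ is continuous, and $\nu_r(f)/r\to\ord f$ as $r\to+\infty$.

Call $r$ \emph{good} if $\nu_r(\varphi(f)-f)>\nu_r(f)$ for all $f\in D^\times$. By \eqref{eq:initial}, the elements $f$ satisfying this inequality form a group. If it contains all monomials, then it contains $\cL\setminus\{0\}$ by the ultrametric inequality. So it suffices to test the $n$ generators of $\cL$, and the set of good $r$ is open. The analogous group for $\ord$ contains $R\setminus\{0\}$ by hypothesis, hence is $D^\times$. Therefore all large $r$ are good.

\begin{lemma}\label{le:good}
Every $r\in\RR$ is good.
\end{lemma}

\begin{proof}
Otherwise, let $r$ be the largest number which is not good. For $r'>r$ we have $\nu_{r'}\circ\varphi=\nu_{r'}$. By continuity, $\nu_r\circ\varphi=\nu_r$. By \eqref{eq:initial}, $\varphi$ induces an automorphism $\varphi_r$ of the group $\ini_r(D^\times)$, with $\varphi_r(\ini_rf)=\ini_r\varphi(f)$.

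For each $f$ we have $\ini_{r'}f=\ini_{r'}(\ini_rf)$ when $r'$ is close to $r$. Taking $f=\varphi(t^a)$ and $r'>r$, we get
\begin{equation}\label{eq:one side}
\ini_{r'}\varphi_r(t^a)=t^a\ .
\end{equation}
If $\ker\ell_r=0$, then $\varphi_r(t^a)$ is a single term, so it equals $t^a$ and $r$ is good. Hence $\ker\ell_r\ne0$. This kernel meets $\ker\deg$ trivially, so it equals $\ZZ e$ with $\deg e>0$. Put $z=t^e$. The residue field of $\nu_r$ is $\CC(z)$, and $\varphi_r$ acts on it as a field automorphism. Since $\varphi$ preserves $\nu_r$, \eqref{eq:one side} gives
$$\varphi_r(t^a)=\Phi_a(z)\,t^a,\qquad\Phi_a\in\CC(z),\quad\Phi_a(0)=1\ .$$

As $\deg e\ne0$, the element $z$ is not central. So $t^az=\zeta zt^a$ for some $a$, with $\zeta$ not a root of unity. Applying $\varphi_r$ gives $\Phi_e(\zeta z)=\Phi_e(z)$. Hence $\Phi_e=1$, and $\varphi_r$ fixes $\CC(z)$.

Now let $0\ne f\in R$, and write $\ini_rf=g(z)t^a$ with $g\in\CC[z^{\pm1}]$. For every $k\in\ZZ$ we have $\varphi^k(f)\in R\subset\cL$ and
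$$\ini_r\varphi^k(f)=g(z)\,\Phi_a(z)^k\,t^a\ .$$
Thus $g\Phi_a^k$ is a Laurent polynomial for all $k\in\ZZ$. So $\Phi_a$ has neither zeros nor poles in $\CC^\times$, and $\Phi_a(0)=1$ forces $\Phi_a=1$. We conclude that $\ini_r\varphi(f)=\ini_rf$ on $R\setminus\{0\}$, hence on $D^\times$. So $r$ is good, a contradiction. The lemma is proved.
\end{proof}

Finally, let $0\ne f\in R$ be homogeneous of degree $d$. If $\varphi(f)\ne f$, then $\varphi(f)-f\in\cL$ has a term of degree greater than $d$. Hence $\nu_r(\varphi(f)-f)<\nu_r(f)$ for $r\ll0$, contrary to Lemma \ref{le:good}. The theorem is proved.
\end{proof}

\end{document}
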